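\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title[Nonflat Entire Graphs for the Thin One-Phase Problem]{Nonflat Entire Graphs for the\\ Thin One-Phase Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

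\begin{document}

\begin{abstract}
For every $n\ge14$, we construct a global minimizer of the thin one-phase problem in $\R^{n+1}$ whose free boundary is the graph of a smooth, nonaffine function on all of $\R^{n-1}$. This is a counterpart of the Bombieri--De Giorgi--Giusti minimal graph. It shows that the Bernstein-type theorem of Engelstein, Fern\'andez-Real and Yu fails in high dimensions.

We also prove a gradient estimate which implies that graphical thin free boundaries are smooth in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns entire solutions to the \emph{thin one-phase problem},
\begin{equation}\label{eq:thin}
\left\{
\begin{array}{rcll}
u&\ge&0&\quad\text{in }\R^{n+1},\\
\Delta u&=&0&\quad\text{in }\R^{n+1}\setminus\Lambda(u),\\
\de^{1/2}_\nu u&=&1&\quad\text{on }F(u).
\end{array}
\right.
\end{equation}
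Points are written $X=(x,y)\in\R^n\times\R$, and all functions are even in $y$. The \emph{contact set} is $\Lambda(u):=\{u=0\}\cap\{y=0\}$, and the \emph{free boundary} $F(u)$ is its boundary within $\{y=0\}$. The last condition says that $u(X+s\nu)/\sqrt s\to1$ as $s\downarrow0$, where $\nu$ is the unit normal to $F(u)$ in $\{y=0\}$ that points away from $\Lambda(u)$.

The problem was introduced by Caffarelli--Roquejoffre--Sire \cite{CRS10} through the energy
\begin{equation}\label{eq:J}
\cJ_\cO(u):=\int_\cO|\nabla u|^2+c_*\cH^n\big(\{u>0\}\cap\{y=0\}\cap\cO\big).
\end{equation}
We fix $c_*$ so that minimizers solve \eqref{eq:thin} in the viscosity sense. The basic example is the \emph{half-plane solution} $U(x_n,y)$, where
\[
U(d,y):=\Big(\tfrac12\big(d+\sqrt{d^2+y^2}\,\big)\Big)^{1/2}.
\]

\subsection{Bernstein's problem}
Entire minimal graphs over $\R^m$ are hyperplanes for $m\le7$, while Bombieri--De Giorgi--Giusti \cite{BDG69} found nonflat ones for $m\ge8$. Engelstein, Fern\'andez-Real and Yu \cite{EFY23} proved the analogue of the first statement for \eqref{eq:thin}. Let $n^*_{\rm thin}$ be the supremum of those $n$ for which all minimizing cones in $\R^{n+1}$ are half-plane solutions. By \cite[Theorem 1.8]{EFY23}, if $n\le n^*_{\rm thin}+1$ and the contact set of a viscosity solution is the subgraph of a continuous function, then the solution is a half-plane solution. Since $n^*_{\rm thin}\ge2$ by \cite{DS15b}, this covers $n\le3$. See \cite{FR24} for the flatness of axially symmetric stable cones when $n\le5$.

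The authors of \cite{EFY23} expected their theorem to fail in high dimensions, and pointed out that a counterpart of the example in \cite{BDG69} was missing. Our main result provides one.

\begin{thm}\label{thm:main}
Let $n\ge14$. There is a global minimizer $u$ of \eqref{eq:J} in $\R^{n+1}$ with
\[
\Lambda(u)=\{(x',x_n,0):x_n\le f(x')\},
\]
where $f\in C^\infty(\R^{n-1})$ is not affine.
\end{thm}

\begin{rem}
For $n=14$, the solution is invariant under $O(6)\times O(7)$, and its blow-down is a cylinder over a singular minimizing cone. In particular, $n^*_{\rm thin}\le12$. We do not expect $14$ to be optimal, and we do not address the range $4\le n\le13$.
\end{rem}

For the classical one-phase problem, the first dimension with singular minimizing cones is $7$, by \cite{DJ09} and \cite{Ope26}, and Bernstein-type theorems appear in \cite{EFY23,ELZ26}. The closest result for a nonlocal problem is the recent construction of nonflat entire minimizing graphs for the fractional perimeter by del Pino--Wei \cite{DW26}.

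Both \cite{BDG69} and \cite{DW26} trap the graph between ordered barriers built around the Simons cone, which has a symmetry exchanging its two sides. In \eqref{eq:thin} there is no symmetry between the two phases, and even the aperture of the cone is not explicit.

We therefore argue differently. We construct a cone $V$ by separating variables in sphero-conal coordinates; related coordinates were used for two-valued harmonic functions in \cite{Yan25}. A convexity property of the resulting Riccati equation yields barriers on both sides of $V$. Their linearization resembles the supersolution used by Cabr\'e \cite{Cab12} for saddle solutions. We then blow up monotone minimizers that are close to the cylinder over $V$, and obtain a nonflat global minimizer that is monotone in $x_n$.

The main difficulty is to show that its free boundary projects onto the whole of $\R^{n-1}$. If it does not, the solution has a nontrivial limit at one end of the $x_n$-axis. We show that this limit is a leaf of a foliation in the sense of \cite{HS85,DJS22}, and then rule it out by bending the cylinder over the leaf with a hyperbolic distance function. This part is in the spirit of the work of Simon \cite{Sim89,Sim21} and Edelen--Sz\'ekelyhidi \cite{ES24} on minimal hypersurfaces.

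\subsection{Regularity of graphical free boundaries}
The tool used throughout is a linear estimate for the separation of ordered minimizers. It holds in all dimensions, and also at singular points. Set $P:=\frac12e_{n+1}$.

\begin{thm}\label{thm:sep}
Let $u\le v$ be minimizers in $B_1\subset\R^{n+1}$ with $0\in F(u)$. Then
\[
v>0\quad\text{in }B_{c\eps},\qquad\text{where }\eps:=\min\{1,(v-u)(P)\}
\]
and $c>0$ depends only on $n$.
\end{thm}

\begin{cor}\label{cor:grad}
Let $u$ be a minimizer in $B_4$ with $0\in F(u)$ and $\de_nu\ge0$. Then
\[
\de_nu(P)\,|\nabla_xu|\le C(n)\,\de_nu\quad\text{in }B_{1/2}\setminus\Lambda(u).
\]
Hence, unless $\de_nu\equiv0$, the free boundary is near $0$ the graph of a smooth function in the direction $e_n$.
\end{cor}

The solutions considered in \cite{EFY23} are monotone minimizers, by Theorem 1.9 and Proposition 6.2 there. So their free boundaries are smooth for every $n$. Corollary~\ref{cor:grad} is the thin version of the gradient estimates in \cite{BG72,DJ11,CC19}. For the strong maximum principle in the classical problem, see \cite{ESV24}. Our proof adapts the sup-convolutions with variable radius of Caffarelli \cite{Caf87}.

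\subsection{Structure of the paper}
Section~\ref{sec:2} contains known facts and comparison principles. Theorem~\ref{thm:sep} and Corollary~\ref{cor:grad} are proved in Section~\ref{sec:3}. The cone and its barriers are constructed in Section~\ref{sec:4}, and the minimizers asymptotic to it are described in Section~\ref{sec:5}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:6}.

\section{Preliminaries and notations}\label{sec:2}

Vectors in $\{y=0\}$ are called horizontal. The letter $\cO$ stands for a bounded Lipschitz open set, even in $y$, whose upper half is connected. We write
\[
w_R(X):=R^{-1/2}w(RX),\qquad w^\lambda:=w_{1/\lambda},\qquad\cD w:=\tfrac12w-X\cdot\nabla w,
\]
so that $\lambda\de_\lambda w^\lambda=\cD w^\lambda$. Let $S(w)$ be the closure of $\{w>0\}\cap\{y=0\}$. We say that
\[
w\prec\tilde w\ \text{ on }K\qquad\text{if}\qquad w\le\tilde w\ \text{ on }K\ \text{ and }\ \tilde w>0\ \text{ on }K\cap S(w).
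\]
A \emph{minimizing cone} is a nonzero $\frac12$-homogeneous global minimizer.

We use the following facts. For (M1) and (M2) see \cite{CRS10,DS15b,EKPSS21}, and for (M3) see \cite{DR12,DS12,DS15,DS15b}.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item A minimizer $u$ in $B_1$ is subharmonic, and it is harmonic off $\Lambda(u)$. If it has a zero in $B_{1/2}$, then $\|u\|_{C^{1/2}(B_{3/4})}\le C$. If $0\in S(u)$, then $u\ge c|y|$ in $B_{3/4}$.
\item Locally bounded sequences of minimizers subconverge locally uniformly to minimizers, and the sets $S(u)$ and $F(u)$ converge locally in Hausdorff distance. Blow-ups at free boundary points are minimizing cones. So are blow-downs of global minimizers with $F(u)\ne\emptyset$.
\item Smooth points are dense in the free boundary of a minimizer, and Lipschitz free boundaries are smooth. If minimizers converge, then their free boundaries converge smoothly near each smooth point of the limit.
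\end{enumerate}

Near a smooth piece of $F(u)$, let $\pi(X)$ be the nearest point of $F(u)$, let $r=|X-\pi(X)|$, and let $\nu$ be the normal at $\pi(X)$. Put $d=(X-\pi(X))\cdot\nu$ and $U_0=U(d,y)$. By \cite[Theorem 3.1]{DS15}, the quotient $u/U_0$ has an expansion in powers of $d$ and $r$ with smooth coefficients, which may be differentiated. Its leading coefficient is $1$. Hence
\begin{equation}\label{eq:exp}
\begin{gathered}
u=U_0\big(1+O(r)\big),\qquad\nabla_xu=\frac{U_0}{2r}\Big(\big(1+O(r)\big)\nu+O(r^2)\Big),\\
\cD u=-\pi(X)\cdot\nabla_xu+\frac{U_0}{r}\,O(r^2),
\end{gathered}
\end{equation}
where the terms $O(r^j)$ have gradient $O(r^{j-1})$. The bounds are uniform when the free boundaries converge smoothly.

The boundary Harnack inequality in slit domains \cite[Corollary 3.4]{DS20} states the following. Let $K\subset\{y=0\}$ be any closed set. Two positive even harmonic functions in $B_1\setminus K$ that vanish continuously on $K$ and agree at $P$ are comparable in $B_{1/2}$, with a dimensional constant. We use it in this form.

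\begin{lem}\label{lem:BH}
Let $u\not\equiv0$ be a minimizer in $B_1$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $w\ge0$ is continuous, and superharmonic off $\Lambda(u)$, then
\[
w\ge c\,\Big(\inf_{B_{1/8}(P)}w\Big)\frac{u}{u(P)}\quad\text{in }B_{1/2}.
\]
\item If $v$ is a minimizer with $\Lambda(v)\subset\Lambda(u)$ and $\|(u-v)_+\|_{L^1(B_1)}\le c\,(v-u)(P)$, then $u\le v$ in $B_{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Points of $\Lambda(u)$ are regular for the Dirichlet problem, since $u$ is a barrier. So (i) follows by harmonic replacement in a smaller slit ball. In (ii), the function $(u-v)_+$ is subharmonic and vanishes on $\Lambda(u)$. By harmonic replacement again, it is at most $C\|(u-v)_+\|_{L^1}u/u(P)$ in $B_{3/4}$. Add this multiple of $u$ to $v-u$, and argue as in (i) in $B_{3/4}$.
\end{proof}

\begin{lem}\label{lem:CP}
Let $u$ and $v$ be minimizers in $\cO$, one of which is a minimizer in a neighborhood of $\overline\cO$. If $u\le v$ on $\de\cO$, then $u\le v$ in $\cO$.
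\end{lem}

\begin{proof}
Since $\cJ(\min\{u,v\})+\cJ(\max\{u,v\})=\cJ(u)+\cJ(v)$, the minimum and the maximum are minimizers in $\cO$. Say that $u$ extends. Replacing it by $\min\{u,v\}$ in $\cO$ gives a minimizer in the larger set, which equals $u$ by unique continuation in $\{y>0\}$. The other case is the same.
\end{proof}

\begin{defi}
Let $W\ge0$ be continuous, and positive for $y\ne0$. We call $W$ a \emph{lower barrier} if it is subharmonic and, for each $X_\circ\in F(W)$, there are $s_j\downarrow0$ and a minimizing cone $G$ with
\[
\liminf_j s_j^{-1/2}W(X_\circ+s_jX)\ge G(X)\quad\text{for all }X.
\]
We call $W$ an \emph{upper barrier} if it is superharmonic in $\{W>0\}$ and the corresponding inequality $\limsup\le G$ holds.
\end{defi}

Nonzero minimizers are barriers of both kinds.

\begin{lem}\label{lem:slide}
Let $u\not\equiv0$ be a minimizer in $\cO$, continuous in $\overline\cO$.
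\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $W\not\equiv u$ is a lower barrier and $W\le u$, then $W\prec u$ in $\cO$.
\item Let $W_s\not\equiv u$, $s\in[0,1]$, be lower barriers, continuous in $(s,X)\in[0,1]\times\overline\cO$, such that $\{(s,X):X\in S(W_s)\}$ is closed. If $W_0\le u$ in $\cO$ and $W_s\prec u$ on $\de\cO$ for all $s$, then $W_1\le u$ in $\cO$.
\end{enumerate}
The same holds for upper barriers, with the inequalities reversed.
\end{lem}

\begin{proof}
(i) By Lemma~\ref{lem:BH}(i), locally $|u-W|\ge\eps u$ for some $\eps>0$. If the conclusion fails, then $F(W)$ and $F(u)$ have a common point. Blowing up there gives minimizing cones with $\theta G_1\le G_2$ for some $\theta>1$. Take the largest such $\theta$. By Lemma~\ref{lem:BH}(i) and homogeneity, $G_2=\theta G_1$. This contradicts the free boundary condition at a smooth point.

(ii) The set of $s$ with $W_s\le u$ is closed. For such $s$ we have $W_s\prec u$ on $\overline\cO$ by (i). So $W_{s'}$ vanishes on $\Lambda(u)$ for $s'$ near $s$, and the maximum principle in $\cO\setminus\Lambda(u)$ gives $W_{s'}\le u$. For upper barriers we get $W_{s'}>0$ on $S(u)$, and conclude in the same way.
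\end{proof}

\section{Separation of ordered minimizers}\label{sec:3}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We may assume $\eps>0$. By Lemma~\ref{lem:BH}(i) and (M1),
\begin{equation}\label{eq:gap}
v\ge(1+3\eta)u\quad\text{in }B_{1/2},\qquad\eta:=c\eps.
\end{equation}
Let $\cO=\{|x|<\frac14,\ |y|<\frac14\}$. Let $\phi=\zeta^4$, where $\zeta(x)\ge0$ is smooth, compactly supported in $\{|x|<\frac14\}$, and equal to $1$ near $0$. For $0\le\delta\le c\eta$ define
\[
\bar u_\delta(x,y):=\max_{\nu\in\mathbb S^{n-1}}u\big(x+\delta\phi(x)\nu,\ |\nu+\delta\nabla\phi(x)|\,y\big).
\]
We claim that $W_\delta:=(1+\eta)(\bar u_\delta+C_0\delta|y|^{3/2})$ is a lower barrier if $C_0=C_0(n)$ is large.

\step{Step 1: Almost conformal maps.}
Fix $X_\circ=(x_\circ,y_\circ)$ and $\nu_\circ\in\mathbb S^{n-1}$. Put $k=|\nu_\circ+\delta\nabla\phi(x_\circ)|$, and let $O$ be the smallest rotation taking $(\nu_\circ+\delta\nabla\phi(x_\circ))/k$ to $\nu_\circ$. Set
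\[
A:=\frac{kO-I-\delta\,\nu_\circ\otimes\nabla\phi(x_\circ)}{\delta\phi(x_\circ)},\qquad\nu(x):=\frac{\nu_\circ+A(x-x_\circ)}{|\nu_\circ+A(x-x_\circ)|},
\]
with $A=0$ if $\delta\phi(x_\circ)=0$. Then $\nu_\circ^TA=0$, so $D\nu(x_\circ)=A$. Also $|D^j\nu(x_\circ)|\le C\zeta(x_\circ)^{-j}$ for $j=1,2$, while $|D^j\phi|\le C\zeta^{4-j}$ for $j\le3$. Hence the map $\Phi(x,y):=(x+\delta\phi\nu,|\nu+\delta\nabla\phi|y)$ satisfies
\[
D\Phi(X_\circ)=k\begin{pmatrix}O&0\\0&1\end{pmatrix}+O(\delta|y_\circ|),\qquad|D^2\Phi(X_\circ)|\le C\delta,\qquad u\circ\Phi\le\bar u_\delta.
\]

\step{Step 2: The barrier property.}
Choose $\nu_\circ$ attaining the maximum at $X_\circ$, so that $u\circ\Phi$ touches $\bar u_\delta$ from below. If $y_\circ\ne0$, then (M1) and interior estimates give
\[
\Delta(u\circ\Phi)(X_\circ)\ge-C\delta\big(|\nabla u|+|y_\circ||D^2u|\big)(\Phi(X_\circ))\ge-C\delta|y_\circ|^{-1/2}.
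\]
This is absorbed by $\Delta|y|^{3/2}=\frac34|y|^{-1/2}$. If $y_\circ=0$ and $\bar u_\delta(X_\circ)>0$, then $u\circ\Phi$ is smooth near $X_\circ$. For $\delta>0$, the term $|y|^{3/2}$ then prevents any $C^2$ function from touching $W_\delta$ from above there. Thus $W_\delta$ is subharmonic where it is positive, and so everywhere.

The set $S(W_\delta)$ consists of the points $(x,0)$ with $(x+\delta\phi(x)\nu,0)\in S(u)$ for some $\nu$. So if $X_\circ\in F(W_\delta)$, we can choose $\nu_\circ$ with $\Phi(X_\circ)\in F(u)$. A blow-up of $(1+\eta)u\circ\Phi$ at $X_\circ$ is then a minimizing cone multiplied by $(1+\eta)k^{1/2}\ge1$. The claim follows.

\step{Step 3: Sliding.}
By \eqref{eq:gap}, the bound $u\ge c|y|$, and Lemma~\ref{lem:slide}(i), we have $W_\delta\prec v$ on $\de\cO$. The inequality is strict for $|y|=\frac14$. Lemma~\ref{lem:slide} gives $W_\delta\prec v$ in $\cO$ for all $\delta\le c\eta$. Since $S(W_\delta)$ contains $\{|x|=\delta,\ y=0\}$, we are done.
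\end{proof}

\begin{cor}\label{cor:sep}
Let $u\le v\le M$ be minimizers in $B_2$. Then $u(\cdot+h)\le v$ in $B_{1/2}$ for all horizontal $h$ with $|h|\le c(n,M)\,(v-u)(P)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:sep} and Harnack's inequality around the points of $F(u)\cap B_{5/4}$. This gives $\Lambda(v)\subset\Lambda(u(\cdot+h))$ in $B_1$. The difference $u(\cdot+h)-u$ is $O(|h|)$ both in $L^1(B_1)$ and at $P$. So Lemma~\ref{lem:BH}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grad}]
Use Corollary~\ref{cor:sep} with $v=u(\cdot+se_n)$ and let $s\downarrow0$. If $\de_nu\not\equiv0$, then $\de_nu(P)>0$, so $u$ is monotone in an open cone of horizontal directions. Thus $F(u)$ is a Lipschitz graph, and it is smooth by (M3).
\end{proof}

Near a smooth free boundary, an approximate ordering in $L^1$ is enough.

\begin{lem}\label{lem:order}
Let $V\not\equiv0$ be a minimizer with smooth free boundary in a neighborhood of $\overline\cO$. Let $K\subset\cO$ be compact, and let $Q\in\cO\cap\{y>0\}$. There is $c>0$ with the following property. If $u,v$ are minimizers in $\cO$ with $|u-V|+|v-V|\le c$ and
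\[
\|(u-v)_+\|_{L^1(\cO)}<c\,(v-u)(Q),
\]
then $u\prec v$ on $K$.
\end{lem}

\begin{proof}
Put $\eps=\|(u-v)_+\|_{L^1}$ and $\eta=(v-u)(Q)$. By Lemma~\ref{lem:slide}(i), it suffices to show $u\le v$ near $K$. Harnack's inequality gives $v-u\ge c'\eta$ on any fixed compact subset of $\cO\cap\{y>0\}$. Near a point of $\{y=0\}\setminus F(V)$ the two contact sets coincide, and Lemma~\ref{lem:BH}(ii) applies.

It remains to treat a small ball centered on $F(V)$, which we rescale to $B_1$. By (M3) and \eqref{eq:exp}, there is a horizontal unit vector $e$ with $\de_eu\ge cU_0/r$ there. For $\varrho\le\frac34$, let $M(\varrho)$ be the least $M\ge0$ with
\[
\Lambda(v)\cap B_\varrho\subset\Lambda(u(\cdot-Me)).
\]
If $M(\varrho)>0$, then $u\ge cM(\varrho)^{1/2}$ at some zero of $v$. So (M1) gives $M(\varrho)^{n+3/2}\le C\eps$. We claim that
\begin{equation}\label{eq:iter}
M(\varrho)\le(1-c)M(\varrho+s)+C\eps s^{-n-1/2}.
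\end{equation}

Write $M=M(\varrho+s)$. By the previous bound, we may assume $C\eps s^{-n-1/2}\le M\le s/4$. Let $\tilde u=u(\cdot-Me)\le u$, and rescale a ball of radius $s/2$ centered on $F(\tilde u)\cap B_{\varrho+s/2}$ to unit size. After this rescaling,
\[
\|(\tilde u-v)_+\|_{L^1}\le C\eps s^{-n-3/2},\qquad(v-\tilde u)(P)\ge cM/s-C\eps s^{-n-3/2}.
\]
Lemma~\ref{lem:BH}(ii) and Theorem~\ref{thm:sep} show that $\Lambda(v)\cap B_\varrho$ lies at distance at least $cM$ from $F(\tilde u)$. This proves \eqref{eq:iter}.

Iterating \eqref{eq:iter} along a geometric sequence of increments with ratio close to $1$ gives $M(\frac12)\le C\eps$. By Lemma~\ref{lem:BH}(ii), $u(\cdot-C\eps e)\le v$ in $B_{1/4}$. Since $\eps\ll\eta$, Corollary~\ref{cor:sep} lets us undo the translation near $0$.
\end{proof}

\section{A minimizing cone and its barriers}\label{sec:4}

In this section and the next, $n=13$. We write
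\[
x=(x^1,x^2)\in\R^6\times\R^7,\qquad r_i=|x^i|,\qquad z_i=r_i^2,\qquad\rho=|X|.
\]
A function of $(z_1,z_2,|y|)$ is called \emph{symmetric}. With $\de_i=\de/\de z_i$, the Laplacian of such a function is given by
\[
\Delta=4z_1\de_1^2+12\de_1+4z_2\de_2^2+14\de_2+\de_y^2.
\]

\subsection{Separation of variables}
Let $a,b>0$ with $a+b=1$. Let $\mu_-\in[-a,0]$ and $\mu_+\in[0,b]$ be the roots in $\tau$ of
\begin{equation}\label{eq:roots}
\rho^2\tau^2-\big(bz_1-az_2+(b-a)y^2\big)\tau-aby^2=0.
\end{equation}
They are smooth except on $\Gamma:=\{y=0,\ bz_1=az_2\}$, where $m:=\mu_+-\mu_-$ vanishes. Define
\[
\Pi:=(\tau+a)(b-\tau),\qquad l:=\tfrac72(\tau+a)-3(b-\tau),\qquad h:=\tfrac1{16}(\tau+a-b),
\]
and $\cA:=\tau\Pi\,\de_\tau^2+(\frac12\Pi-\tau l)\de_\tau$. In these sphero-conal coordinates,
\[
\Delta_{\mathbb S^{13}}=\frac4m\big(\cA_{\mu_+}-\cA_{\mu_-}\big).
\]

Consider the two eigenvalue problems of Jacobi type
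\begin{align*}
-\cA\psi_+-\Pi\psi_+'+(\tfrac l4+h)\psi_+&=D_+\psi_+&&\text{on }[0,b],\\
\cA\psi_-+(\tfrac l4-h)\psi_-&=-D_-\psi_-&&\text{on }[-a,0].
\end{align*}
They are symmetric for the weights $|\tau|^{\pm1/2}(\tau+a)^2(b-\tau)^{5/2}$. We take the first eigenvalues, which are continuous in $a$. The eigenfunctions $\psi_\pm$ are positive and analytic on the closed intervals.

A first eigenvalue lies between the minimum and the weighted mean of the potential. As $b\to0$, we get $D_+\to\frac{15}{16}$ and $D_-\le\frac{13}{16}$. As $a\to0$, we get $D_-\to\frac{11}{16}$ and $\limsup D_+\le\frac1{16}$, because the limiting weight on $[0,1]$ is even about $\frac12$. So we may fix $a$ with $D_+=D_-=:D$.

Now both $\sqrt\tau\,\psi_+$ and $\psi_-$ solve $\cA\psi=(h-\frac l4-D)\psi$, and $h-\frac l4$ has slope $-\frac{25}{16}$. Therefore
\[
V:=C\rho^{1/2}\mu_+^{1/2}\,\psi_+(\mu_+)\,\psi_-(\mu_-)
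\]
satisfies $\Delta_{\mathbb S^{13}}V=-\frac{25}4V$, and is harmonic, off $\Lambda(V)=\{y=0,\ bz_1\le az_2\}$. Near $\Gamma$ we have $\rho\mu_+=\sqrt{ab}\,(d+r)+O(r^2/\rho)$. So we can choose $C$ such that $V$ solves \eqref{eq:thin} away from the origin.

Put $\omega_\pm:=\pm\frac14+\tau\psi_\pm'/\psi_\pm$. Both functions solve the Riccati equation
\begin{equation}\label{eq:ric}
\Pi\,(\tau\omega'+\omega^2)=\tau l\omega-D\tau+\tfrac{ab}{16}.
\end{equation}

\begin{lem}\label{lem:ode}
The functions
\[
g_+(s):=(s+a)\,\omega_+(s)\ \text{ on }[0,b],\qquad g_-(s):=-(s+b)\,\omega_-(-s)\ \text{ on }[0,a]
\]
are positive and nonincreasing. Moreover, $\kappa:=a/b$ satisfies $\frac{11}{26}\le\kappa\le\frac65$.
\end{lem}

\begin{proof}
Let $T_+=b$ and $T_-=a$. We have $g_+(0)=\frac a4$ and $g_-(0)=\frac b4$. By \eqref{eq:ric}, $s(T_\pm-s)g_\pm'=R_\pm(s,g_\pm)$, where
\begin{align*}
R_+(s,c)&=\frac{s\,(l(s)+b-s)\,c-(b-s)c^2}{s+a}-Ds+\frac{ab}{16},\\
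R_-(s,c)&=\frac{s\,(a-s-l(-s))\,c+(a-s)c^2}{s+b}-Ds-\frac{ab}{16}.
\end{align*}
Up to affine functions of $s$, these equal $c(2a-c)/(s+a)$ and $c(\frac52b+c)/(s+b)$. So $R_+(\cdot,c)$ is strictly convex for $0<c<2a$, and $R_-(\cdot,c)$ is strictly convex for $c>0$. Since $R_\pm(T_\pm,g_\pm(T_\pm))=0$,
\begin{equation}\label{eq:ends}
\tfrac72g_+(b)=D-\tfrac a{16},\qquad3g_-(a)=D+\tfrac b{16},
\end{equation}
and $R_\pm(T_\pm,c)$ has the sign of $c-g_\pm(T_\pm)$. In particular,
\begin{equation}\label{eq:star}
R_\pm(\cdot,c)>0\text{ on }(s_1,T_\pm]\quad\Longrightarrow\quad g_\pm<c\text{ on }(s_1,T_\pm].
\end{equation}
Differentiating the equations at $s=0$ gives
\begin{equation}\label{eq:slopes}
\begin{aligned}
\tfrac{3b}2g_+'(0)&=\tfrac14(b+l(0))+\tfrac1{16}-D,\\
\tfrac a2g_-'(0)&=\tfrac14(a-l(0))-\tfrac1{16}-D=\de_sR_-(0,\tfrac b4).
\end{aligned}
\end{equation}

\step{Step 1: Positivity.}
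Suppose $g_+$ has a first zero $s_1$. If $s_1<b$, then $R_+(s,0)=\frac{ab}{16}-Ds$ is nonpositive at $s_1$, and so negative on $(s_1,b]$. This forces both $g_+\le0$ on $[s_1,b]$ and $g_+(b)>0$, which is absurd. If $s_1=b$, then $D=\frac a{16}$. Hence $R_+(s,g_+(s))>0$ just to the left of $b$, which is again absurd.

Thus $g_+>0$, and $D>0$ by \eqref{eq:ends}. Then $g_-(a)>0$ and $R_-(\cdot,0)<0$, so $g_->0$.

\step{Step 2: Monotonicity.}
Suppose $g_\pm'(s_1)>0$ at an interior point, and let $c=g_\pm(s_1)$. For $g_+$ we may choose $s_1$ with $c<2a$. If $R_\pm(s_0,c)\le0$ for some $s_0<s_1$, then convexity gives $R_\pm(\cdot,c)>0$ on $[s_1,T_\pm]$, against \eqref{eq:star}. So $R_\pm(\cdot,c)>0$ on $[0,s_1]$, and hence $c\ge g_\pm(0)$.

For $g_+$, this contradicts $0<R_+(0,c)=\frac ba(\frac{a^2}{16}-c^2)$. For $g_-$, we have shown that it cannot increase at levels below $\frac b4$. So $g_-\ge\frac b4$ on $[0,s_1]$, and $g_-'(0)\ge0$. Now $R_-(0,\frac b4)=0$, so \eqref{eq:slopes} and strict convexity give $R_-(\cdot,\frac b4)>0$ on $(0,a]$. This contradicts \eqref{eq:star}.

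\step{Step 3: The aperture.}
Insert $g_\pm'(0)\le0$ and $g_\pm(T_\pm)\le g_\pm(0)$ into \eqref{eq:slopes} and \eqref{eq:ends}. With $l(0)=\frac72a-3b$ and $a+b=1$, we get
\[
11b-11a\le16D\le15a,\qquad15a-7b\le16D\le11b.
\]
These give the bounds on $\kappa$.
\end{proof}

\begin{lem}\label{lem:key}
The functions $f_1:=\de_1V$ and $f_2:=-\de_2V$ are comparable to $V/(\rho^2m)$. Off $\Lambda(V)$, they satisfy
\[
8z_2(\kappa\de_1+\de_2)f_1\ge-\tfrac{81}{16}f_1,\qquad8z_1(\de_1+\kappa^{-1}\de_2)f_2\ge-\tfrac{81}{16}f_2.
\]
\end{lem}

\begin{proof}
By \eqref{eq:roots}, $\rho^2\mu_+|\mu_-|=aby^2$. So, at fixed $y\neq0$, we have $d\log V=\sum_\pm\omega_\pm(\mu_\pm)\,d\mu_\pm/\mu_\pm$. Also
\[
\de_1\mu_\pm=\pm\frac{\mu_\pm(b-\mu_\pm)}{\rho^2m},\qquad\de_2\mu_\pm=\mp\frac{\mu_\pm(\mu_\pm+a)}{\rho^2m}.
\]
Hence
\[
f_i=\frac V{\rho^2m}\big(G_i^+(\mu_+)-G_i^-(\mu_-)\big),\qquad G_1^\pm=(b-\tau)\omega_\pm,\quad G_2^\pm=(\tau+a)\omega_\pm.
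\]
By Lemma~\ref{lem:ode}, the bracket lies between two positive constants, and each $G_i^\pm$ is nonincreasing.

The vector field $Y=\rho^2(a\de_1+b\de_2)$ satisfies $Y\rho^2=\rho^2$ and $Y\mu_\pm=\mp\mu_\pm^2/m$. So the bracket does not decrease along $Y$, and
\begin{align*}
-Y\log f_i&\le1-\frac{\mu_+^2+\mu_-^2}{m^2}+\frac{\mu_+\omega_+(\mu_+)-\mu_-\omega_-(\mu_-)}m\\
&\le\frac{2\mu_+|\mu_-|}{m^2}+\frac{a\mu_+}{4(a+\mu_+)m}.
\end{align*}
Here we used $\mu_-\omega_-\ge0$ and $g_+\le\frac a4$. Next, \eqref{eq:roots} gives
\[
\frac{z_2}{b\rho^2}=\frac{(b-\mu_+)(b-\mu_-)}{b^2},\qquad\frac{z_1}{a\rho^2}=\frac{(a+\mu_+)(a+\mu_-)}{a^2}.
\]
For the first inequality, set $s=\frac{\mu_+(b-\mu_-)}{bm}$, so that $1-s=\frac{|\mu_-|(b-\mu_+)}{bm}$. For the second, set $s=\frac{\mu_+(a+\mu_-)}{am}$, so that $1-s=\frac{|\mu_-|(a+\mu_+)}{am}$. In both cases, the left-hand side is at least $-(16s(1-s)+2s)f_i\ge-\frac{81}{16}f_i$.
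\end{proof}

\subsection{The barriers}
For $k>0$, let $e=e_k(z)$ be the decreasing bijection of $(0,\infty)$ defined by
\[
z=e^{-\frac{2k}{1+2k}}(e+1+2k)^{-\frac{2+2k}{1+2k}},\qquad\text{and let}\quad E_k:=z(e^2+2ke).
\]
Here $e$ is a function, not Euler's number. Then $E_k(0^+)=1$, and
\begin{equation}\label{eq:E}
\begin{gathered}
E_k'=-e,\qquad-\frac{ze'}e=\frac{e+1+2k}{2(e+k)}\le1+\frac1{2k},\\
c(1+z)^{-\frac1{2k}}\le E_k\le C(1+z)e.
\end{gathered}
\end{equation}
Define
\[
W_+:=V\big(z_1+E_\kappa(z_2),\,z_2,\,y\big),\qquad W_-:=V\big(z_1,\,z_2+E_{1/\kappa}(z_1),\,y\big).
\]
The dilates $W_\pm^\lambda$ are given by the same formulas, with $\lambda^2E(z/\lambda^2)$ in place of $E(z)$. As $\lambda\downarrow0$, they converge monotonically to $V$ from above and from below.

\begin{lem}\label{lem:barrier}
$W_+$ is an upper barrier and $W_-$ is a lower barrier. Their blow-ups at free boundary points are half-plane solutions. In $\{W_\pm>0,\ r_1r_2\ne0\}$ we have
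\begin{equation}\label{eq:gain}
\mp\Delta W_\pm\ge c\,\frac{|\cD W_\pm|}{1+\rho^2}>0.
\end{equation}
\end{lem}

\begin{proof}
We evaluate $f_1$ and $f_2$ at the shifted point. Since $V$ is harmonic there,
\begin{align*}
\Delta W_+&=4(z_2e^2-E)\,\de_1f_1-8z_2e\,\de_2f_1-(4z_2e'+14e)f_1\\
&=-e\,\big[8z_2(\kappa\de_1+\de_2)f_1+(14+4z_2e'/e)f_1\big]\\
&\le-\big(10-\tfrac2\kappa-\tfrac{81}{16}\big)ef_1\le-\tfrac15ef_1,
\end{align*}
by \eqref{eq:E} and Lemmas~\ref{lem:ode} and~\ref{lem:key}. In the same way,
\[
\Delta W_-\ge\big(8-2\kappa-\tfrac{81}{16}\big)ef_2\ge\tfrac12ef_2.
\]
Since $|\cD W_\pm|=2(E+ze)f_i$, we obtain \eqref{eq:gain}. The set $\{r_1r_2=0\}$ is polar, so it is removable for these differential inequalities.

On $F(W_+)$ we have $z_2>0$, so the shift is smooth there. The function $z_1-\kappa z_2$ defines $\Gamma$, and its squared gradient is $4z_1+4\kappa^2z_2$. After the shift,
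\[
|\nabla(z_1+E-\kappa z_2)|^2=4z_1+4z_2(e+\kappa)^2=4(z_1+E)+4\kappa^2z_2.
\]
So the shift preserves the distance to the free boundary to first order, and the blow-ups of $W_+$ are half-plane solutions. The same computation applies to $W_-$.
\end{proof}

\begin{prop}\label{prop:min}
For each $\lambda>0$ there is $\eps>0$ such that, if $|\theta-1|\le\eps$, every minimizer $v$ in $B_1$ with boundary values $\theta V$ satisfies $W_-^\lambda\le v\le W_+^\lambda$. In particular, $V$ is a minimizing cone.
\end{prop}

\begin{proof}
We first control $v$ at the fixed boundary; compare \cite[Section 6]{EFY23}. Let $X\in B_1\cap\{y=0\}$ be close to $X_\circ\in\de B_1\cap\{y=0\}$, and put $s=1-|X|$.

Suppose $V(X_\circ)>0$. Then $v(X+\frac s4e_{n+1})\ge c$, by harmonicity in the half-ball. So $v(X)>0$ by the H\"older bound in (M1). Suppose instead that $X_\circ\notin S(V)$. Since $v$ lies below the harmonic extension of its boundary values, which are Lipschitz near $X_\circ$, we have $v\le Cs^{3/4}$ in $B_s(X)$. So $X\notin S(v)$ by the lower bound in (M1).

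It follows that $v\in C(\overline B_1)$ and $S(v)\cap\de B_1\subset S(V)$. Since $f_i\ge cV/\rho^2$, for small $\eps$ we have $W_-^{\lambda'}\prec v\prec W_+^{\lambda'}$ on $\de B_1$ for all $\lambda'\ge\lambda$. For large $\lambda'$, we have $W_-^{\lambda'}=0<W_+^{\lambda'}$ on $\overline B_1\cap\{y=0\}$, so the inequalities hold in $B_1$ by the maximum principle. Lemma~\ref{lem:slide} gives them for $\lambda'=\lambda$. For $\theta=1$, letting $\lambda\downarrow0$ gives $v=V$.
\end{proof}

\section{Minimizers asymptotic to the cone}\label{sec:5}

\begin{prop}\label{prop:leaf}
Let $v\ne V$ be a symmetric global minimizer in $\R^{13+1}$ with $v_R\to V$ as $R\to\infty$. Set
\[
N(R):=\|\cD v_R\|_{L^1(B_2\setminus B_1)}.
\]
Then $N$ is bounded, and $N(sR)/N(R)$ has a positive limit as $R\to\infty$, locally uniformly in $s>0$. Moreover, $\de_1v\ge0\ge\de_2v$, the free boundary $F(v)$ is smooth, and one of the following holds for all large $R$:
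\begin{enumerate}[leftmargin=2.5em]
\item[$(+)$] $\cD v\ge0$, $\ v\ge V$, and $\rho\,|\cD v|\le CR^3N(R)\,|\de_2v|$ in $B_{2R}$;
\item[$(-)$] $\cD v\le0$, $\ v\le V$, and $\rho\,|\cD v|\le CR^3N(R)\,|\de_1v|$ in $B_{2R}$.
\end{enumerate}
In both cases, $|v_R-V|(e_{n+1})\ge cN(R)$.
\end{prop}

\begin{proof}
By (M3), $F(v_R)\to\Gamma$ smoothly away from the origin. Let
\[
\xi_R:=\big(|\nabla_xv_R|^2+\rho^{-2}v_R^2\big)^{1/2},
\]
and define $\xi$ in the same way from $V$. By \eqref{eq:exp} and Lemma~\ref{lem:key}, $N$ is bounded, and on any fixed annulus
\begin{equation}\label{eq:far}
\de_1v_R\ge c\,\xi_R,\qquad-\de_2v_R\ge c\,\xi_R\qquad\text{for large }R.
\end{equation}

\step{Step 1: The linearized equation.}
Let $w=\cD v_R/\xi_R$. By \eqref{eq:exp}, both $w$ and the unit vector $(\nabla_xv_R,v_R/\rho)/\xi_R$ are uniformly Lipschitz on annuli. It follows that $q_R:=\Delta\xi_R/\xi_R$ is uniformly bounded there. Near $F(v_R)$ we have $w=-\pi\cdot\nu+O(r^2)$. So the flux of $\xi_R^2\nabla w$ through thin tubes around $F(v_R)$ tends to zero. On the rest of $\Lambda(v_R)$, the weight $\xi_R$ vanishes. Since $\cD v_R$ is harmonic off $\Lambda(v_R)$, we obtain
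\begin{equation}\label{eq:weak}
\int\xi_R^2\,\big(\nabla w\cdot\nabla\varphi-q_Rw\varphi\big)=0
\end{equation}
for all Lipschitz $\varphi$ supported in the annulus. We also have
\begin{equation}\label{eq:sup}
|\cD v_R|\le C\,\|\cD v_R\|_{L^1}\,\xi_R,
\end{equation}
where the norm is taken on a slightly larger annulus. Away from $\Gamma$ this is a standard estimate for harmonic functions. Near a point of $\Gamma$ with normal $e$, apply Lemma~\ref{lem:order} to $(v_R)^{1\pm s}$ and $v_R(\cdot+Mse)$, with $M=C\|\cD v_R\|_{L^1}$, and let $s\downarrow0$.

Suppose that $R_j\to\infty$ and that $\cD v_{R_j}/N(R_j)$ is bounded in $L^1$ on each annulus. By \eqref{eq:sup}, a subsequence converges in $L^1$ on annuli to some $Z$. Pull back by symmetric diffeomorphisms of the $x$ variables that tend to the identity and take $\Gamma$ to $F(v_{R_j})$. The weights become comparable to $\xi^2$. So Caccioppoli's inequality lets us pass to the limit in \eqref{eq:weak}. Thus $Z/\xi$ is locally a limit of symmetric Lipschitz functions in the weighted $H^1$ norm, and it solves \eqref{eq:weak} with the coefficients of $V$.

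\step{Step 2: The spectrum of the cone.}
Let $H$ be the completion of the symmetric Lipschitz functions on $\mathbb S^{13}$ for the norm given by $\int\xi^2(|\nabla w|^2+w^2)$. On $H$, consider
\[
Q(w):=\int_{\mathbb S^{13}}\xi^2|\nabla w|^2-\xi\,(\Delta_{\mathbb S^{13}}\xi)\,w^2.
\]
Let $H_0$ be the closure of those Lipschitz functions that vanish on $\Gamma$. Since $\Gamma\cap\mathbb S^{13}$ is a single orbit, $H_0$ has codimension at most one. For $w\in H_0$, integration by parts shows that $\xi w\in H_0^1(\mathbb S^{13}\setminus\Lambda(V))$ and $Q(w)=\int|\nabla(\xi w)|^2$.

Hence $H$ embeds compactly in $L^2(\xi^2)$. Let $\theta_1<\theta_2\le\dots$ be the eigenvalues of $Q$, with eigenfunctions $\phi_j/\xi$ and $\phi_1>0$. On $H_0$, the Rayleigh quotient has minimum $\frac{25}4$, attained only at multiples of $V/\xi$. So $\theta_1\le\frac{25}4$.

We claim that $\theta_2>\frac{25}4$. Otherwise, the span of the first two eigenfunctions meets $H_0$ in a multiple of $V/\xi$, which must then be an eigenfunction for $\theta_2$. This is impossible, since $V$ is not orthogonal to $\phi_1$.

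For a lower bound on $\theta_1$, let $J=r_2^{-1/\kappa}f_1$ if $\kappa\ge1$, and $J=r_1^{-\kappa}f_2$ otherwise. It is homogeneous of some degree $\beta\ge-\frac52$. The computation in Lemma~\ref{lem:barrier}, with $E=z^{-1/(2k)}=2kze$ and without the quadratic term, gives $\Delta J<0$. The functions $r_2^{-1/\kappa}/r_1$ and $r_1^{-\kappa}/r_2$ have zero normal derivative on $\Gamma$. So, by \eqref{eq:exp}, $J/\xi$ has no flux at $\Gamma$. Its singularity is at most $O(1/r_i)$, along a set of codimension at least $6$, and gives no boundary term. Testing against $\phi_1/\xi$, we find
\[
\theta_1>\beta(\beta+12)\ge-\tfrac52\cdot\tfrac{19}2.
\]

If $Z$ is as in Step 1, then $\int Z(\rho\,\cdot)\phi_j$ is a combination of the two powers $\rho^\gamma$ with $\gamma(\gamma+12)=\theta_j$. By the bounds above, for small $\delta>0$ exactly one of all these exponents lies in $[-5,\frac12+\delta]$. It belongs to $\phi_1$, and we denote it by
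\[
\gamma\in(-\tfrac52,\tfrac12].
\]

\step{Step 3: Fast decay is impossible.}
Suppose $N(R)\le CR^{-11/2}$ for all large $R$. By \eqref{eq:far} and \eqref{eq:sup}, $|R\de_Rv_R|\le CR^{-11/2}|\de_iv_R|$ near the unit sphere, for $i=1,2$. Integrating from $R$ to $\infty$ along the corresponding characteristics, and scaling back, we get
\[
V(z_1,z_2+CR^{-7/2},y)\le v\le V(z_1+CR^{-7/2},z_2,y)\quad\text{near }\de B_R.
\]
Since $\kappa^{\pm1}<3$, the shifts defining $W_\pm^\lambda$ are at least $c_\lambda R^{-3}$ there, by \eqref{eq:E}. So for each $\lambda$ and all large $R$, we have $W_-^\lambda\prec v\prec W_+^\lambda$ on $\de B_R$. Sliding as in Proposition~\ref{prop:min} gives $W_-^\lambda\le v\le W_+^\lambda$ everywhere. Hence $v=V$, a contradiction.

\step{Step 4: The asymptotics of $\cD v$.}
Let $\Upsilon(s)=\max\{s^\delta,s^{-11/2}\}$. Given $R$, let $R'\ge1$ maximize $N(R')/\Upsilon(R'/R)$. If $R'$ stayed bounded along a sequence $R\to\infty$, we would be in the situation of Step 3. So $R'\to\infty$.

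Since $\Upsilon$ is submultiplicative, $N(sR')\le\Upsilon(s)N(R')$ whenever $sR'\ge1$. By Steps 1 and 2, every limit of $\cD v_{R'}/N(R')$ is a nonzero multiple of $\rho^\gamma\phi_1$. In particular, $N(sR')/N(R')\to s^{\gamma-1/2}$. As $-\frac{11}2<\gamma-\frac12<\delta$, the maximality of $R'$ forces $R'/R\to1$. Therefore
\begin{equation}\label{eq:asym}
\frac{N(sR)}{N(R)}\to s^{\gamma-1/2},\qquad\text{and subsequentially}\quad\frac{\cD v_R}{N(R)}\to\pm c\,\rho^\gamma\phi_1.
\end{equation}

\step{Step 5: Conclusion.}
Suppose the sign $+$ occurs in \eqref{eq:asym}; the other case is symmetric. For large $R$ in the subsequence and small $s>0$, Lemma~\ref{lem:order} gives $v\le v^{1+s}$ on $\de B_R$. By Lemma~\ref{lem:CP}, this holds in $B_R$. Hence $\cD v\ge0$, and so $v\ge V$. By \eqref{eq:asym},
\[
(v_R-V)(e_{n+1})\ge\int_R^{2R}\cD v_s(e_{n+1})\,\frac{ds}s\ge cN(R).
\]

Let $e$ be a unit vector in $\R^6\times\{0\}$, and let $R$ be large. By symmetry and \eqref{eq:far}, $v\le v(\cdot+se)$ on the boundary of $B_R\cap\{x\cdot e>-s/2\}$. By Lemma~\ref{lem:CP}, $\de_1v\ge0$. In the same way, $\de_2v\le0$.

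By Lemma~\ref{lem:slide}(i), $V\prec v$, so $F(v)$ avoids $\{r_2=0\}$. Near each point of $F(v)$ we may then apply Corollary~\ref{cor:grad} in a direction of $\{0\}\times\R^7$. Thus $F(v)$ is smooth and, by \eqref{eq:exp}, $|\cD v|\le C|\de_2v|$ near that point.

The same bound holds locally away from $F(v)$. Indeed, $-\de_2v$ is harmonic off the contact set when $x^2$ is regarded as a variable in $\R^9$, so the strong maximum principle and Hopf's lemma apply. For large $\rho$, \eqref{eq:far} and \eqref{eq:sup} give $|\cD v|\le C\rho^2N(\rho)|\de_2v|$. Finally, $\gamma>-\frac52$ and \eqref{eq:asym} imply $1+\rho^3N(\rho)\le CR^3N(R)$ for $1\le\rho\le2R$. This proves $(+)$.
\end{proof}

\section{Construction of the entire graph}\label{sec:6}

Now $n=14$. We write points as $(X,t)$, where $X=(x^1,x^2,y)$ is as before, $\rho=|X|$, and $t=x_{14}$. Functions of $X$ are extended as constants in $t$; this preserves minimality in both directions. Let $Q$ be the point with $y=1$ and all other coordinates zero.

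\begin{prop}\label{prop:exist}
There is a global minimizer $u\ne V$ in $\R^{14+1}$, symmetric in $X$, with $\de_tu\ge0$ and $0\in F(u)$, such that $u_R\to V$ as $R\to\infty$.
\end{prop}

\begin{proof}
The maximum of two minimizers with ordered boundary values is a minimizer for the larger values. So each Dirichlet problem has a largest minimizer. It depends monotonically on the data, inherits their symmetries, and remains the largest one in subdomains.

\step{Step 1: Monotone minimizers in a cylinder.}
Fix a small $\eps>0$. Let $v_\pm$ be the largest minimizers in $\{\rho<1\}\subset\R^{13+1}$ with data $(1\pm\eps)V$. By Lemma~\ref{lem:CP}, $v_-\le V\le v_+$. For $T>1$, let $u^{(T)}$ be the largest minimizer in $\{\rho<1,\ |t|<T\}$ that equals $v_\pm$ for $t=\pm T$ and
\[
\big(1+\eps\max\{-1,\min\{t,1\}\}\big)V\quad\text{for }\rho=1.
\]
By slicing, $v_\pm$ are the only minimizers in this cylinder with their own boundary values. So $v_-\le u^{(T)}\le v_+$. Comparing $u^{(T)}$ with its translates then gives $\de_tu^{(T)}\ge0$. A competitor that equals $v_\pm$ for $\pm t\ge1$ shows that
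\[
\int_{1<\pm t<T}\big[\cJ(u^{(T)}(\cdot,t))-\cJ(v_\pm)\big]\,dt\le C,
\]
where the integrands are nonnegative and $C$ is independent of $T$.

Let $T\to\infty$ along a subsequence. We obtain a symmetric minimizer $w_\eps$ in $\{\rho<1\}$, nondecreasing in $t$. By the last bound and lower semicontinuity, its limits as $t\to\pm\infty$ are minimizers with data $(1\pm\eps)V$. By Lemmas~\ref{lem:CP} and~\ref{lem:slide}(i), the upper limit is positive at $X=0$, and the lower one vanishes near $X=0$ in $\{y=0\}$. So $F(w_\eps)$ meets the $t$-axis, and after a translation $0\in F(w_\eps)$.

By Corollary~\ref{cor:grad} and symmetry, the blow-up of $w_\eps$ at $0$ is $U(t,y)$. By Proposition~\ref{prop:min}, $w_\eps\to V$ uniformly as $\eps\to0$.

\step{Step 2: Rescaling.}
Fix $\delta_\circ<\|U(t,y)-V\|_{L^\infty(B_1)}$ so small that $V$ is the only symmetric, $t$-independent minimizing cone within $\delta_\circ$ of $V$ in $L^\infty(B_1)$. This is possible. Indeed, by (M3), the contact set of such a cone is $\{y=0,\ z_1\le\kappa'z_2\}$. Strict monotonicity of the first Dirichlet eigenvalue on the sphere gives $\kappa'=\kappa$, and the free boundary condition fixes the multiple of $V$.

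Let $s_\eps$ be the largest $s\le1$ with $\|(w_\eps)_s-V\|_{L^\infty(B_1)}=\delta_\circ$. By Step 1, it exists and tends to $0$. A subsequence of $(w_\eps)_{s_\eps}$ converges to a symmetric monotone global minimizer $u$ with $0\in F(u)$. Moreover, $\|u_R-V\|_{L^\infty(B_1)}\le\delta_\circ$ for $R\ge1$, with equality at $R=1$.

By Corollary~\ref{cor:grad}, a blow-down of $u$ is either independent of $t$ or smooth at its vertex. In the second case it would be $U(t,y)$. The choice of $\delta_\circ$ shows that it is $V$.
\end{proof}

It remains to prove that $F(u)$ is an entire graph. We need to dilate a barrier by a factor that depends on $t$, without disturbing the free boundary condition.

For $L>0$, $\rho\le L/2$ and $|t|\le2L$, let $\lambda_L(\rho,t)\ge1$ be the solution to
\[
(\lambda-1)(L^2-\rho^2/\lambda)=t^2.
\]
It is a smooth function of $(\rho^2/L^2,t/L)$, and
\begin{equation}\label{eq:lam}
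1+t^2/L^2\le\lambda_L\le1+2t^2/L^2.
\end{equation}

\begin{lem}\label{lem:bend}
Let $s>0$ and $\lambda=s\lambda_L(\rho,t)$. Given $w=w(X)$, set $B(X,t):=\lambda^{1/2}w(X/\lambda)$. Wherever $w$ is smooth,
\[
\Delta B=\lambda^{-3/2}\big(\Delta w+\mathfrak e\,\cD w\big)(X/\lambda),\qquad|\mathfrak e|\le C\lambda^2/L^2.
\]
If $0\notin F(w)$ and the blow-ups of $w$ on $F(w)$ are half-plane solutions, then so are those of $B$ on $F(B)$.
\end{lem}

\begin{proof}
We have $\cosh\log(L\lambda_L/\rho)=(L^2+\rho^2+t^2)/(2L\rho)$. So $\log(L\lambda_L/\rho)$ is the distance to $(L,0)$ for the hyperbolic metric $(d\rho^2+dt^2)/\rho^2$. Hence $\log(\rho/\lambda)$ has gradient of length $1/\rho$.

It follows that the differential of $(X,t)\mapsto X/\lambda$ is $1/\lambda$ times an orthogonal projection, followed by an isometry. On $\{y=0\}$ it preserves the $y$ direction. This gives the last assertion. In polar coordinates, the same identity shows that the second-order terms match. What remains is the stated formula, with
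\[
\mathfrak e=\lambda^2\big(\de_\rho^2+\tfrac{14}\rho\de_\rho+\de_t^2\big)\log\lambda_L.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:ends}
The minimizer $u$ of Proposition~\ref{prop:exist} tends locally uniformly to $+\infty$ as $t\to+\infty$, and to $0$ as $t\to-\infty$.
\end{prop}

\begin{proof}
Since $0\in F(u)\cap F(V)$ and $u\ne V$, Lemma~\ref{lem:slide}(i) shows that
\begin{equation}\label{eq:cross}
\text{neither }u\ge V\text{ nor }u\le V\text{ holds everywhere.}
\end{equation}
Suppose the first assertion fails. By (M1), $[u]_{C^{1/2}(\R^{15})}\le C$, so $u(\cdot,t)$ increases to a symmetric global minimizer $v(X)$. It has a free boundary, since otherwise it would be constant, whereas $u$ is unbounded. Its blow-downs lie above $V$, so they equal $V$ by Lemma~\ref{lem:slide}(i). By \eqref{eq:cross}, we are in case $(+)$ of Proposition~\ref{prop:leaf}. Write $N=N(R)$.

\step{Step 1: We have $(v_R-u_R)(Q)=o(N)$ as $R\to\infty$.}
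Otherwise $(v_R-u_R)(Q)\ge cN$ along a sequence $R\to\infty$. Let $\cO=\{\rho<R,\ 0<t<2R\}$. We claim that there is a small $\eta_\circ>0$, independent of $R$, such that with $\varkappa:=\eta_\circ RN$,
\begin{equation}\label{eq:room}
u\prec v^\lambda(\cdot+h)\qquad\text{for all horizontal }|h|\le2\varkappa
\end{equation}
in the following two situations:
\begin{enumerate}[label=(\alph*)]
\item on $\overline\cO$, if $\lambda\ge1$;
\item on $\overline\cO\cap\{\rho=R\}$, if $|\lambda-1|\le\eta_\circ$.
\end{enumerate}
Indeed, (a) follows from Corollary~\ref{cor:sep} at a scale comparable to $R$, Lemma~\ref{lem:slide}(i), and $v^\lambda\ge v$. For (b), rescale by $R$. On $\{\frac12<\rho<2,\ |t|<3\}$, the right-hand side of \eqref{eq:room} then differs from $v_R$ by $O(\eta_\circ N)$, both in $L^1$ and at $Q$. So Lemma~\ref{lem:order} applies.

Let $\hat v\le v$ be obtained from $v$ by replacing $r_2$ with $r_2+\varkappa$. By (a) at the origin and $\de_1v\ge0$, it is positive on $\{r_2=0\}$. So its free boundary is smooth and satisfies the condition in \eqref{eq:thin}. For $\rho\le\frac32R$, Proposition~\ref{prop:leaf} gives
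\[
\Delta\hat v=-\frac{12\varkappa}{r_2}|\de_2v|,\qquad|\cD\hat v|\le|\cD v|+4R\varkappa|\de_2v|\le\frac{CR^3N}{r_2}|\de_2v|
\]
in $\{\hat v>0,\ r_2>0\}$, with $v$ evaluated at the shifted point.

Take $0<\eta\ll\eta_\circ$ and $L=R/\sqrt\eta$. For $(1+\eta)^{-1}\le s\le1$, set
\[
B_s(X,t):=\hat v^\lambda(X),\qquad\lambda=s\lambda_L(\rho,t-R).
\]
In Lemma~\ref{lem:bend} we have $|\mathfrak e\,\cD\hat v|\le C\eta RN|\de_2v|/r_2$, which is less than $|\Delta\hat v|$. So the $B_s$ are upper barriers in $\cO$, and they are not harmonic.

By (a), $u\le B_1$. By \eqref{eq:lam}, we have $\lambda\ge1$ on the two ends of $\cO$, and $|\lambda-1|\le2\eta$ throughout. So \eqref{eq:room} gives $u\prec B_s$ on $\de\cO$ for all $s$. By Lemma~\ref{lem:slide}, for $s=(1+\eta)^{-1}$,
\[
u(X,R)\le B_s(X,R)\le v^s(X)\qquad\text{when }\rho<R.
\]
Letting $R\to\infty$, we get $v\le v^s$ with $s<1$. This contradicts $\cD v\ge0$, $\cD v\not\equiv0$.

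\step{Step 2: $u$ lies above $V$ away from the axis.}
The function $v_R-u_R$ is nonnegative and harmonic for $y>0$. By Step 1, it is $o(N)$ in $L^1_{\rm loc}$. Since $v\ge V$, so is $(V-u_R)_+$. On the other hand, $(u_R-V)(Q)\ge cN$ by Proposition~\ref{prop:leaf} and Step 1. Apply Lemma~\ref{lem:order} at all large scales. For each $\delta>0$, we find $R_\delta$ with
\begin{equation}\label{eq:narrow}
V\prec u\quad\text{on }\{\rho\ge R_\delta,\ \rho\ge\tfrac\delta2|t|\}.
\end{equation}

\step{Step 3: The contradiction.}
Fix a small $\delta$, and let
\[
\sigma(R):=\inf\{s>0:W_-^s\le u\text{ on }\{\rho\le\delta R,\ |t|\le R\}\}.
\]
We first show that $\sigma(R)=o(R)$. Fix $s>0$. Since $V>W_-^s$ on $S(W_-^s)$, we have $u_R\ge W_-^s$ on $B_4\cap\{y=0\}$ for large $R$. In the upper half-ball, $u_R-W_-^s$ is superharmonic and converges uniformly to $V-W_-^s>0$. By the Poisson formula, it is nonnegative in $B_2$ for large $R$, as required.

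Now let $R$ be large with $\sigma(2R)>0$, and let $|t_\circ|\le R$. In $\{\rho<\delta R,\ |t-t_\circ|<R\}$, consider
\[
B_s(X,t):=W_-^\lambda(X),\qquad\lambda=s\lambda_{R/2}(\rho,t-t_\circ),\qquad\tfrac14\sigma(2R)\le s\le2\sigma(2R).
\]
In Lemma~\ref{lem:bend}, the quantity $|\mathfrak e|(1+\rho^2/\lambda^2)\le C(\lambda^2+\rho^2)/R^2$ is small. So the $B_s$ are lower barriers, by \eqref{eq:gain}.

For the largest $s$ we have $B_s\le u$. For all $s$, we have $B_s\prec u$ on the lateral boundary by \eqref{eq:narrow}. The same holds on the two ends, where $\lambda\ge5s>\sigma(2R)$. By Lemma~\ref{lem:slide}, $B_s\le u$ for the smallest $s$. Evaluating at $t=t_\circ$, we get
\[
\sigma(R)\le\tfrac14\sigma(2R)\quad\text{for all large }R.
\]
Since $\sigma(R)=o(R)$, it follows that $\sigma\equiv0$. So $u\ge V$, contradicting \eqref{eq:cross}.

\step{Step 4: The other end.}
Suppose that $u(\cdot,t)$ decreases to $v\not\equiv0$ as $t\to-\infty$. Since $v\le C\rho^{1/2}$, it does not vanish on all of $\{y=0\}$, so it has a free boundary. Its blow-downs lie below $V$, and hence equal $V$. By \eqref{eq:cross}, we are in case $(-)$ of Proposition~\ref{prop:leaf}.

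We repeat Steps 1 to 3 with the order reversed. In Step 1, the cylinder is $\{\rho<R,\ -2R<t<0\}$, and $\hat v\ge v$ is obtained by replacing $r_1$ with $r_1+\varkappa$. Now $S(\hat v)$ avoids $\{r_1=0\}$ and $\Delta\hat v=10\varkappa\,\de_1v/r_1$, so the $B_s$ are lower barriers. In Step 3 we use $W_+$; the inequality $u_R\le W_+^s$ on $\{y=0\}$ follows from $S(u_R)\to S(V)$. We conclude that $u\le V$, again contradicting \eqref{eq:cross}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=14$, and let $u$ be given by Proposition~\ref{prop:exist}. By Proposition~\ref{prop:ends} and (M1), on each line in $\{y=0\}$ parallel to the $t$-axis, $u$ vanishes for $t$ very negative and is positive for $t$ large. Since $\de_tu\ge0$, the contact set is the subgraph of a function $f:\R^{13}\to\R$.

By Corollary~\ref{cor:grad}, $f$ is smooth. It is not affine, because $F(u_R)$ converges to the singular cone $\Gamma\times\R$. For $n>14$, extend $u$ as a constant in the additional variables.
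\end{proof}

\end{document}
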